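\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbN}{\mathbb{N}}\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\I}{\mathrm{i}}\newcommand{\E}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\nm}[1]{\|#1\|}
\newcommand{\disc}{\mathsf{disc}}

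\title{Optimal learning of gapped ground state properties:\\
recovery from polynomially many i.i.d.\ samples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The expectation of a local observable in the ground state of a gapped lattice Hamiltonian is a function of very many couplings. Learning this function from i.i.d.\ samples is a basic problem in machine learning for quantum many-body physics. For $n$ sites and error $\varepsilon$, the best known guarantees use $\log(n)\,2^{\mathrm{polylog}(1/\varepsilon)}$ samples, and they are exponential in the inverse spectral gap. In this work, we show that the dependence on both $1/\varepsilon$ and the inverse gap is polynomial, and we find the sharp exponent of $1/\varepsilon$. If each interaction depends on $q$ parameters, then the minimax error from $m$ samples is $\sqrt{\log(n)/m}+m^{-1/q}$, up to a polylogarithmic factor in $m$. This holds in every spatial dimension, with unknown Hamiltonian, observable and sampling distribution. The reconstruction map is a weighted $\ell^1$-minimization procedure, modelled on one that Adcock, Dexter and Moraga use for holomorphic functions of unknown anisotropy. The role of holomorphy is taken by a new entropy bound for gapped ground states. We also construct two-dimensional Hamiltonians of constant gap for which every kernel method needs $\exp(c\log^{4/3}(1/\varepsilon))$ samples. Under a hardness assumption on learning parities with noise, the same Hamiltonians rule out noise-robust learning in polynomial time.
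\end{abstract}

\section{Introduction}

Many models in condensed matter physics and materials science take the form of a Hamiltonian $H(\bm y)=\sum_j h_j(y_j)$ on a lattice of $n$ sites, in which each local interaction has its own parameters $y_j$. The quantities of interest are expectations $f(\bm y)=\langle\psi(\bm y),O\psi(\bm y)\rangle$ of observables $O$ in the ground state $\psi(\bm y)$.

Each value of $f$ costs an experiment or a hard computation. Huang, Kueng, Torlai, Albert and Preskill \cite{HKTAP} therefore proposed to learn a surrogate for $f$ from its values at random parameters. Although the number of variables grows with $n$, they showed that this is possible if $H(\bm y)$ has a spectral gap $\gamma$ for all $\bm y$. Lewis, Huang, Tran, Lehner, Kueng and Preskill \cite{Lewis} then reduced the number of samples needed for error $\varepsilon$ to $\log(n)\,2^{\mathrm{polylog}(1/\varepsilon)}$.

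This bound leaves two questions. First, it gives no algebraic rate of convergence. Do $\log(n)\,\mathrm{poly}(1/\varepsilon)$ samples suffice? Second, it is exponential in $1/\gamma$, and the authors of \cite{Lewis} ask in their outlook whether this is inherent in the problem. In this paper we settle both questions for the number of samples. We also show that the methods used so far cannot be made polynomial.

\subsection{Contributions and related work}

Suppose that $y_j\in[-1,1]^q$. We construct a reconstruction map, independent of the Hamiltonian, the observable and the sampling distribution, that has root-mean-square error $O(\varepsilon)$ with probability $1-\delta$ from
\[
\log(\E n/\delta)\cdot\varepsilon^{-\max\{2,q\}}\cdot\big(\gamma^{-1}\log(1/\varepsilon)\big)^{O(1)}
\]
samples.

Several works have extended \cite{HKTAP,Lewis}. Thermal and ground states are treated in \cite{Rouze}, and long-range interactions in \cite{Smid}. The factor $\log(n)$ is removed in \cite{Wanner}, under additional assumptions such as knowledge of the observable. All these bounds are superpolynomial in $1/\varepsilon$. Polynomial dependence is obtained in \cite{Che} when the total number of parameters is bounded. To the best of our knowledge, no bound of the form $\log(n)\,\mathrm{poly}(1/\varepsilon)$ was known for general gapped families. Our contributions are as follows.
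\begin{enumerate}[(i)]
\item We determine the minimax error, for fixed gap, up to a polylogarithmic factor. The upper bound is polynomial in $1/\gamma$.
\item We prove a uniform guarantee: one draw of the sample points works for all Hamiltonians, observables and label errors.
\item For a known observable and affine interactions, we obtain the rate $m^{-1/2}\,\mathrm{polylog}(m)$ from one copy of the ground state per sample, independently of $n$.
\item We show that kernel methods need superpolynomially many samples, and fixed feature maps superpolynomially many features, already in two dimensions. We also give a conditional lower bound on the running time of general algorithms.
\end{enumerate}

The method comes from work of Adcock, Dexter and Moraga \cite{ADM} on holomorphic functions of infinitely many variables. To deal with unknown anisotropy, they fix one very large dictionary, prove that every target has coefficients of small weighted norm in it, and solve a weighted $\ell^1$-minimization problem. The size of the dictionary costs only logarithmic factors, and one event for the sampling matrix gives recovery of the whole class. We follow this plan and use the same optimization problem.

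Their summability estimates for Jacobi coefficients are not available here, because ground state properties are not uniformly holomorphic (Remark \ref{r:holo}). We build the dictionary from nets instead, and the main task is to show that small nets exist. The obstacle is that the interactions near an observable do not determine its expectation. In an Ising chain, for example, a field at a distant end selects the magnetization everywhere. We show that the rest of the system, however large, can affect a local property through only $\mathrm{polylog}(1/\varepsilon)$ bits. The proof combines quasi-adiabatic continuation \cite{HW,Osborne,BMNS} with a counting argument from online learning.

\subsection{Outline}

The setting is described in \S\ref{S:prelim} and the closest earlier result in \S\ref{S:prior}. The main results are stated in \S\ref{S:main}. In \S\ref{S:approx} we prove the entropy and weighted summability estimates. These give the bound in probability in \S\ref{S:prob} and the bounds in expectation in \S\ref{S:exp}. In \S\ref{S:hard} we construct the hard Hamiltonians, using an estimate proved in the appendix.

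\section{Preliminaries}\label{S:prelim}

\subsection{Notation}

We write $[N]=\{1,\dots,N\}$, and $\nm{\cdot}$ for Hilbert space and operator norms. For positive weights $\bm u$, we set $\nm{\bm z}_{1,\bm u}=\sum_\nu u_\nu|z_\nu|$. An \emph{$\eta$-net} of a set of functions is a subset that approximates each member to within $\eta$ in the uniform norm $\nm{\cdot}_\infty$. Given points $\bm y_1,\dots,\bm y_m$, we set $\nm{g}_{\disc}^2=m^{-1}\sum_{k=1}^m|g(\bm y_k)|^2$.

We fix a spatial dimension $D\ge1$, a local dimension $d\ge2$, a range $r_0\ge1$ and a number $q\ge1$ of parameters per interaction. Unless stated otherwise, constants $C,c>0$ depend on these four integers only, and may change between occurrences. We put
\[
\bar q=\max\{2,q\},\qquad \kappa=D(q+1)+q/2+1.
\]

\subsection{The class of gapped ground state properties}

Let $\Omega\subset\bbZ^D$ be a known set of $n\ge2$ sites, each carrying the space $\bbC^d$. We write $|i-j|$ for the $\ell^\infty$-distance and $B(i,R)=\{j\in\Omega:|i-j|\le R\}$. An operator is \emph{supported} in $S\subseteq\Omega$ if it acts as the identity on the other sites. Let $\cU=([-1,1]^q)^\Omega$ and $0<\gamma\le1$.

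\begin{assumption}\label{a:main}
The family $H(\bm y)=\sum_{j\in\Omega}h_j(y_j)$, $\bm y\in\cU$, has the following properties.
\begin{enumerate}[(a)]
\item Each $h_j$ is a $C^1$ map from $[-1,1]^q$ to the Hermitian operators supported in $B(j,r_0)$, with $\nm{h_j(y)}\le1$ and $\nm{h_j(y)-h_j(y')}\le\nm{y-y'}_\infty$.
\item For every $\bm y$, the lowest eigenvalue of $H(\bm y)$ is simple and lies at least $\gamma$ below all the others.
\end{enumerate}
\end{assumption}

Let $\psi(\bm y)$ be a unit ground state and $f_{H,O}(\bm y)=\langle\psi(\bm y),O\psi(\bm y)\rangle$. We define
\[
\cF_i=\{f_{H,O_i}:\nm{O_i}\le1\},\qquad
\cF=\Big\{f_{H,O}:O=\sum_{i\in\Omega}O_i,\ \sum_{i\in\Omega}\nm{O_i}\le1\Big\}.
\]
Here $H$ ranges over all families satisfying Assumption \ref{a:main}, and $O_i$ over Hermitian operators supported in $B(i,r_0)$. All these functions take values in $[-1,1]$.

\begin{remark}
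This is the setting of \cite{Lewis} on a lattice. There the sites are qubits and $O$ is a sum of local terms with $\nm{O}\le1$. By \cite[Thm.~2]{Lewis}, the Pauli coefficients of such an $O$ have $\ell^1$-norm at most $C$, so our normalization differs by a constant factor. A bounded number of interactions per site can be accommodated by dilating the lattice and inserting decoupled sites.
\end{remark}

\section{Learning ground state properties: the results of \cite{Lewis}}\label{S:prior}

Let $\varrho$ be a probability measure on $\cU$ and $\bm y_1,\dots,\bm y_m\sim_{\mathrm{i.i.d.}}\varrho$. A \emph{reconstruction map} $\cT$ turns the data $\{(\bm y_k,f(\bm y_k)+e_k)\}_{k=1}^m$ into a function $\hat f$ on $\cU$. Here $\bm e=(e_k)_{k=1}^m$ is the vector of label errors. In our notation, the benchmark reads as follows.

\begin{theorem}[{\cite[Thm.~1]{Lewis}}]\label{t:lewis}
Let $d=2$, let $\gamma$ be fixed, and let $0<\varepsilon^2<1/\E$ and $0<\delta<1$. There is a reconstruction map that uses $m=\log(n/\delta)\,2^{\mathrm{polylog}(1/\varepsilon)}$ samples and $O(nm)$ time, such that the following holds for each $\varrho$ and each $f\in\cF$. If $\nm{\bm e}_\infty\le\varepsilon^2$, then $\nm{f-\hat f}_{L^2_\varrho}\le\varepsilon$ with probability at least $1-\delta$.
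\end{theorem}

The map is an $\ell^1$-constrained regression onto indicator functions of small boxes, each in $\mathrm{polylog}(1/\varepsilon)$ variables. The factor $2^{\mathrm{polylog}(1/\varepsilon)}$ comes from the $\ell^1$-norm of the coefficients of $f$ in this dictionary. To describe what is possible with arbitrary maps, we define the minimax error
\[
\theta_m=\inf_{\cT}\ \sup_{\varrho}\ \sup_{f\in\cF}\ \Big(\bbE\,\nm{f-\cT(\{(\bm y_k,f(\bm y_k))\}_{k=1}^m)}_{L^2_\varrho}^2\Big)^{1/2}.
\]

\section{Main results}\label{S:main}

\subsection{Bounds in expectation}

\begin{theorem}[Unknown observable]\label{t:minimax}
Let $m\ge3$ and $R_m=\min\{1,\sqrt{\log(n)/m}+m^{-1/q}\}$. Then
\[
c\,R_m\le\theta_m\le C\Big(\frac{\log m}{\gamma}\Big)^{\kappa+1}R_m.
\]
\end{theorem}

In an experiment the labels come from measurements. Fix an informationally complete measurement on $\bbC^d$ with finitely many outcomes. For qubits one can measure a random Pauli operator, as in \cite{HKTAP}. By \emph{single-copy data} we mean the points $\bm y_k$ together with the outcomes of this measurement on every site of one copy of each $\psi(\bm y_k)$.

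\begin{theorem}[Known observable, single-copy data]\label{t:single}
For each $O$ as in the definition of $\cF$, there is an estimator $\hat f$ based on $m\ge3$ single-copy data such that
\[
\Big(\bbE\,\nm{f_{H,O}-\hat f}^2_{L^2_\varrho}\Big)^{1/2}\le C\Big(\frac{\log m}{\gamma}\Big)^{\kappa}m^{-\frac1{2+q}}
\]
for all $\varrho$ and all $H$ satisfying Assumption \ref{a:main}. If the $h_j$ are known to be affine, then $m^{-1/(2+q)}$ can be replaced by $m^{-1/2}$. Here $C$ also depends on the measurement.
\end{theorem}

\subsection{Lower bounds for linear and for efficient methods}

The next theorem shows that a constant gap is compatible with an oscillation in $n$ variables whose amplitude is $\exp(-O(n^{3/4}))$.

\begin{theorem}\label{t:hard}
Let $D=2$, $d=10$, $r_0=q=1$ and $\gamma=1/4$. There is a universal constant $C_0$ such that the following holds for $\Omega=[r]^2$, $r\ge2$, and $\tau=2^{-\lceil C_0r^{3/2}\rceil}$. All the functions
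\[
f_{\bm s}(\bm y)=\tau\cos\Big(\pi\sum_{v\in\Omega}s_vy_v\Big),\qquad\bm s\in\{0,1\}^\Omega,
\]
belong to $\cF$, and they arise from the same single-site observable.
\end{theorem}

\emph{Learning parity with noise} is the problem of finding $\bm s\in\{0,1\}^n$ from uniformly random $\bm y\in\{0,1\}^n$ and the bits $\bm s\cdot\bm y\bmod2$, each flipped independently with a fixed probability $\beta\in(0,1/2)$. The fastest algorithms we know of take time $2^{O(n/\log n)}$ \cite{BKW}.

\begin{corollary}\label{c:hard}
Let $D,d,r_0,q,\gamma$ be as in Theorem \ref{t:hard}.
\begin{enumerate}[(a)]
\item For all small $\varepsilon$ there is a lattice with $n\le C\log^{4/3}(1/\varepsilon)$ sites on which the following holds for the uniform measure $\varrho$. Suppose that the output of a reconstruction map lies in an $N$-dimensional linear space, which may depend on the sample points but not on the labels. If $\bbE\nm{f-\hat f}^2_{L^2_\varrho}\le\varepsilon^2$ for all $f\in\cF$, then $N\ge\exp(c\log^{4/3}(1/\varepsilon))$.
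\item Suppose that an algorithm has training and prediction time $\mathrm{poly}(n,1/\varepsilon)$. Suppose also that, for some constant $C_*$, it achieves $\nm{f-\hat f}_{L^2_\varrho}\le\varepsilon+C_*\nm{\bm e}_2/\sqrt m$ with probability at least $9/10$, for all $\varrho$, all $f\in\cF$ and all label errors, which may depend on the sample points. Then, for some fixed $\beta>0$, learning parity with noise can be solved in time $2^{O(n^{3/4})}$.
\end{enumerate}
\end{corollary}

\subsection{Discussion}

Theorem \ref{t:minimax} says that, up to a polylogarithmic factor, an interacting gapped system needs no more samples than a system of decoupled sites, since the lower bound is proved with the latter. The rate $m^{-1/2}$ in Theorem \ref{t:single} is already the limit for estimating one expectation in a state that does not depend on $\bm y$. We have not tried to optimize the powers of $\log m$ and $1/\gamma$.

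Our upper bounds concern the number of samples only. Unlike the map in Theorem \ref{t:lewis}, our reconstruction maps come with no bound on the running time, and Corollary \ref{c:hard}(b) indicates that no polynomial bound is possible.

Corollary \ref{c:hard}(a) is unconditional. It applies with $N=m$ to every method that is linear in the labels, such as the kernel estimator of \cite{HKTAP} and the ridge regression of \cite{Wanner}. It also applies to regression onto any fixed set of $N$ features, as in \cite{Lewis}. We do not know whether the exponent $4/3$ is sharp.

\begin{remark}\label{r:holo}
For $\bm s=(1,\dots,1)$ and fixed $t>0$, we have $f_{\bm s}(\I t,\dots,\I t)=\tau\cosh(\pi tr^2)\to\infty$ as $r\to\infty$. Thus gapped ground state properties need not have uniformly bounded holomorphic extensions to a complex $\ell^\infty$-neighbourhood of $\cU$. In particular, the theorems of \cite{ADM} cannot be applied directly. See \cite{Harley} for approximate analytic extensions within gapped phases.
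\end{remark}

\subsection{Upper bound in probability}

The upper bound in Theorem \ref{t:minimax} is derived from the following uniform guarantee.

\begin{theorem}\label{t:prob}
Let $0<\delta<1$, $L=\log(\E n/\delta)$ and $m\ge3L$. There is a reconstruction map such that, for every $\varrho$, the following holds with probability at least $1-\delta$. For all $f\in\cF$ and all $\bm e\in\bbR^m$,
\begin{equation}\label{e:main}
\nm{f-\hat f}_{L^2_\varrho}\le C\log\Big(\frac mL\Big)\Bigg(\sqrt{\frac Lm}+\Big(\frac{\log m}{\gamma}\Big)^\kappa m^{-1/\bar q}\Bigg)+C\frac{\nm{\bm e}_2}{\sqrt m}.
\end{equation}
In particular, if $0<\varepsilon\le1/3$ and $\nm{\bm e}_\infty\le\varepsilon$, then the error is at most $C\varepsilon$ whenever
\begin{equation}\label{e:m}
m\ge\log(\E n/\delta)\cdot\varepsilon^{-\bar q}\cdot\big(\gamma^{-1}\log(1/\varepsilon)\big)^{\bar q(2\kappa+1)}.
\end{equation}
\end{theorem}

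\section{Metric entropy and weighted summability}\label{S:approx}

\subsection{Two approximation theorems}

\begin{theorem}\label{t:entropy}
Let $i\in\Omega$, $0<\eta\le1/2$ and $\ell=\gamma^{-1}\log(2/(\gamma\eta))$.
\begin{enumerate}[(a)]
\item The class $\cF_i$ has an $\eta$-net $\cN$ with $\log|\cN|\le C\ell^{D(q+1)}(\gamma\eta)^{-q}$.
\item The subclass in which all $h_j$ are affine has an $\eta$-net $\cN$ with $\log|\cN|\le C\ell^{2D+1}$.
\end{enumerate}
\end{theorem}

Neither bound depends on $n$. Since $\ell\le C\gamma^{-2}\log(1/\eta)$, the two bounds are at most
\begin{equation}\label{e:entropy}
C\big(\gamma^{-1}\log(1/\eta)\big)^{2\kappa-2}\eta^{-q}\qquad\text{and}\qquad C\big(\gamma^{-1}\log(1/\eta)\big)^{2\kappa},
\end{equation}
respectively. The second theorem takes the place of the weighted summability estimates in \cite{ADM}.

\begin{theorem}\label{t:dict}
Let $J\in\bbN$ and $L\ge\log(\E n)$. There are a finite set $\Lambda$, continuous functions $\Psi_\nu$ on $\cU$ and weights $u_\nu>0$, $\nu\in\Lambda$, with
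\begin{equation}\label{e:weights}
\nm{\Psi_\nu}_\infty\le1,\qquad u_\nu^2\ge L,\qquad\sum_{\nu\in\Lambda}\E^{-u_\nu^2}\le1,
\end{equation}
such that the following holds. Write $g_{\bm z}=\sum_\nu z_\nu\Psi_\nu$. For every $f\in\cF$ there is a $\bm c\in\bbR^\Lambda$ with
\[
\nm{f-g_{\bm c}}_\infty\le2^{-J},\qquad\nm{\bm c}_{1,\bm u}\le C\big(\sqrt L+(J/\gamma)^\kappa2^{(\bar q/2-1)J}\big).
\]
\end{theorem}

\subsection{Local operators and approximate eigenvectors}

We use two standard facts. The first is the Lieb--Robinson bound \cite{LR}, in the following form (see \cite[\S3]{NSY}). Let $H=\sum_kh_k$, where $h_k$ is Hermitian, supported in $B(k,r_0)$ and of norm at most one. Let $A$ be supported in $B(j,r_0)$, and let $H_b=\sum_{k\in B(j,b)}h_k$. Then
\begin{equation}\label{e:LR}
\nm{\E^{\I tH}A\E^{-\I tH}-\E^{\I tH_b}A\E^{-\I tH_b}}\le C\nm{A}\E^{C|t|-cb}.
\end{equation}
The second is first-order perturbation theory \cite[Chpt.~II]{Kato}. Along a $C^1$ path $H(t)$ with simple lowest eigenvalue $E(t)$, unit ground states can be chosen so that
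\begin{equation}\label{e:kato}
\psi'=-GH'\psi.
\end{equation}
Here $G$ is the inverse of $H-E$ on $\psi^\perp$, extended by zero. Thus $\nm{G}\le1/\gamma$ if the gap is at least $\gamma$.

The next two lemmas are versions of known facts \cite{HW,Hastings,Osborne,BMNS,Lewis}. We prove them in order to track $\gamma$ and the data on which the operators depend.

\begin{lemma}\label{l:filter}
Let $H$ be as in \eqref{e:LR}, with ground state $\psi$ and gap at least $\gamma$. Let $s\in\bbN$, and let $A$ be Hermitian and supported in $B(j,r_0)$ with $\nm A\le1$. There are Hermitian operators $P_j(A)$ and $K_j(A)$ with $\nm{P_j(A)}\le1$ and
\[
\nm{P_j(A)\psi-\langle\psi,A\psi\rangle\psi}\le2\E^{-s},\qquad\nm{\I K_j(A)\psi+GA\psi}\le4s\gamma^{-1}\E^{-s}.
\]
They are supported in $B=B(j,C_1s/\gamma)$, for a constant $C_1$. For given $s$ and $\gamma$, they are continuous functions of $A$ and $(h_k)_{k\in B}$ alone.
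\end{lemma}

\begin{proof}
Let $w$ be the $s$-fold convolution of the uniform probability density on $[-3/\gamma,3/\gamma]$. It is even and supported in $[-T,T]$, where $T=3s/\gamma$. Its transform $\hat w(\omega)=\int w(t)\E^{\I t\omega}\dd t$ satisfies $\hat w(0)=1$ and $|\hat w(\omega)|\le3^{-s}\le\E^{-s}$ for $\omega\ge\gamma$. Choose $b=Cs/\gamma$ so that the right-hand side of \eqref{e:LR} is at most $\E^{-s}$ for $|t|\le T$. With $A(t)=\E^{\I tH_b}A\E^{-\I tH_b}$, set
\[
P_j(A)=\int w(t)A(t)\dd t,\qquad K_j(A)=\int w(t)\int_0^tA(t')\dd t'\dd t.
\]
These operators are supported in $B(j,b+r_0)$. Replacing $H_b$ by $H$ changes them by at most $\E^{-s}$ and $T\E^{-s}$, respectively. After this replacement, $A(t)\psi=\E^{\I t(H-E)}A\psi$. Hence $P_j(A)\psi$ becomes $\hat w(H-E)A\psi$. Since $\int tw(t)\dd t=0$, the vector $\I K_j(A)\psi$ becomes $(\hat w(H-E)-I)GA\psi$. The bound on $\hat w$ now gives both estimates.
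\end{proof}

\begin{lemma}\label{l:decay}
Every $f\in\cF_i$ satisfies $|f(\bm y)-f(\bm y')|\le\sum_jb_j\nm{y_j-y_j'}_\infty$, where $b_j=C\gamma^{-1}\E^{-c\gamma|i-j|}$.
\end{lemma}

\begin{proof}
Move a single $y_j$ along a segment with unit $\ell^\infty$-speed. Then $A=H'$ is supported in $B(j,r_0)$ and $\nm A\le1$. By \eqref{e:kato}, $f'=-2\operatorname{Re}\langle\psi,O_iGA\psi\rangle$, so $|f'|\le2/\gamma$. This suffices if $|i-j|\le r_0+C_1/\gamma$. Otherwise, let $s\ge1$ be the largest integer with $r_0+C_1s/\gamma<|i-j|$. Then $K_j(A)$ commutes with $O_i$, and so $\operatorname{Re}\langle\psi,\I O_iK_j(A)\psi\rangle=0$. Lemma \ref{l:filter} gives $|f'|\le8s\gamma^{-1}\E^{-s}\le b_j$.
\end{proof}

We now realize the values of $f$ as approximate eigenvalues of local operators, all with the same approximate eigenvector. Given $i$ and $s$, let
\[
S=B(i,s/\gamma),\qquad S^+=B(i,(1+C_1)s/\gamma),\qquad\cU_S=\{\bm y\in\cU:y_j=0\text{ for }j\notin S\}.
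\]

\begin{lemma}\label{l:eig}
Let $f=f_{H,O_i}\in\cF_i$ and $\bm y\in\cU_S$. There is a Hermitian operator $M(\bm y)$, supported in $S^+$, such that
\[
\nm{(M(\bm y)-f(\bm y))\psi(\bm0)}\le C(s/\gamma)^{D+1}\E^{-s}.
\]
For given $s$, $\gamma$ and $\bm y$, it depends only on $O_i$ and the maps $(h_j)_{j\in S^+}$.
\end{lemma}

\begin{proof}
Let $\psi_t$, $t\in[0,1]$, be ground states of $H(t\bm y)$ satisfying \eqref{e:kato}, with $\psi_0=\psi(\bm0)$. The operators $A_j(t)=\frac{\mathrm d}{\mathrm dt}h_j(ty_j)$ have norm at most one and vanish for $j\notin S$. Apply Lemma \ref{l:filter} to $H(t\bm y)$ and set $K(t)=\sum_{j\in S}K_j(A_j(t))$. Then
\[
\nm{\psi_t'-\I K(t)\psi_t}\le\zeta_0:=4|S|s\gamma^{-1}\E^{-s}.
\]
Let $U_t$ be the unitary solution of $U_t'=\I K(t)U_t$, $U_0=I$. Since $(U_t^*\psi_t)'=U_t^*(\psi_t'-\I K(t)\psi_t)$, we get $\nm{U_1\psi_0-\psi_1}\le\zeta_0$. Now set $M(\bm y)=U_1^*P_i(O_i)U_1$, where $P_i(O_i)$ is formed for $H(\bm y)$. This operator has the stated support and dependence, and
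\[
\nm{(M(\bm y)-f(\bm y))\psi_0}=\nm{(P_i(O_i)-f(\bm y))U_1\psi_0}\le2\E^{-s}+2\zeta_0.\qedhere
\]
\end{proof}

\subsection{An abstract counting lemma}

Commuting Hermitian matrices of size $N$ have at most $N$ joint eigenvalues. We need a substitute for approximate eigenvalues of matrices that need not commute.

\begin{lemma}\label{l:count}
Let $X$ be a finite set and $M(x)$, $x\in X$, be Hermitian operators on $\bbC^N$. Let $0<\eta\le1$ and $k=\lfloor\log_2N\rfloor+3$. Let $\cG$ be a set of functions $g:X\to[-1,1]$, for each of which there is a unit vector $\psi_g\in\bbC^N\otimes\bbC^{N'}$, for some $N'$, with
\[
\nm{(M(x)\otimes I-g(x))\psi_g}\le\frac{\eta}{4k},\qquad x\in X.
\]
Then $\cG$ is a union of at most $(1+4|X|/\eta)^k$ sets of uniform diameter at most $2\eta$.
\end{lemma}

The first step below adapts Nayak's bound for serial quantum encodings \cite{Nayak}. The second is the usual passage from mistake trees to covers \cite{Littlestone,RST}. For expectations in arbitrary states, the corresponding tree depth is of order $\eta^{-2}\log N$ \cite{ACHKN}. The eigenvector property removes the factor $\eta^{-2}$.

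\begin{proof}
Say that $\cV\subseteq\cG$ has \emph{depth at least $0$} if it is nonempty. Say that it has \emph{depth at least $h+1$} if there are $x\in X$ and $t\in\bbR$ such that both $\{g\in\cV:g(x)\le t-\eta/2\}$ and $\{g\in\cV:g(x)\ge t+\eta/2\}$ have depth at least $h$. Depth is monotone under inclusion.

\medskip\noindent\textit{Step 1: The depth of $\cG$ is less than $k$.}
Otherwise there is a complete binary tree with $2^k$ leaves, with a pair $(x,t)$ at each inner node and a function $g_w\in\cG$ at each leaf $w$. We have $g_w(x)\le t-\eta/2$ wherever the path to $w$ turns left, and $g_w(x)\ge t+\eta/2$ wherever it turns right. Label the left and right edges leaving a node by the spectral projections of $M(x)$ for $(-\infty,t)$ and $[t,\infty)$. Let $W_w=\Pi_k\cdots\Pi_1$ be the product of the projections on the path to $w$, with $\Pi_1$ at the root. Summing from the leaves upwards gives $\sum_wW_w^*W_w=I$.

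On the range of $I-\Pi_a$, the spectrum of the relevant $M(x)$ is at distance at least $\eta/2$ from $g_w(x)$. Hence $\nm{((I-\Pi_a)\otimes I)\psi_{g_w}}\le1/(2k)$ for each $a$. Telescoping gives $\nm{(W_w\otimes I)\psi_{g_w}-\psi_{g_w}}\le1/2$, and so $\nm{W_w}\ge1/2$. Therefore
\[
N=\sum_w\operatorname{tr}(W_w^*W_w)\ge2^k/4>N,
\]
which is a contradiction.

\medskip\noindent\textit{Step 2: Counting.}
Write $X=\{x_1,x_2,\dots\}$. We claim that a set $\cV$ of depth at most $h$ is a union of at most $(1+4p/\eta)^h$ sets of diameter at most $2\eta$ on $\{x_1,\dots,x_p\}$. This is clear for $p=0$. For $p\ge1$, split $\cV$ into the sets
\[
\cV_a=\{g\in\cV:a\eta\le g(x_p)<(a+1)\eta\},\qquad a\in\bbZ.
\]
At most $4/\eta$ of them are nonempty. If $\cV_a$ and $\cV_{a'}$ both have depth $h$, then $|a-a'|\le1$, since otherwise $\cV$ would have depth at least $h+1$. So the union of the pieces of depth $h$ has diameter at most $2\eta$ at $x_p$. Apply the induction hypothesis to this union and to each remaining piece. If $h=0$, there are no remaining pieces and we get one set. If $h\ge1$, the number of sets is at most
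\[
\big(1+4(p-1)/\eta\big)^h+(4/\eta)\big(1+4(p-1)/\eta\big)^{h-1}\le(1+4p/\eta)^h.
\]
The claim and Step 1 give the result.
\end{proof}

\subsection{Proofs of Theorems \ref{t:entropy} and \ref{t:dict}}

\begin{proof}[Proof of Theorem \ref{t:entropy}]
\textit{Step 1: Fixed local data.}
Let $s=\lceil C_2\log(2/(\gamma\eta))\rceil$, where $C_2$ is a large constant. The numbers $b_j$ of Lemma \ref{l:decay} satisfy
\[
\sum_jb_j\le C\gamma^{-D-1},\qquad\sum_{j\notin S}b_j\le C\gamma^{-D-1}\E^{-cs}\le\eta/2.
\]
Let $X\subset\cU_S$ be a grid of mesh $c\gamma^{D+1}\eta$. Then $\log|X|\le C|S|s$. For each $\bm y\in\cU$ there is a $\bm y'\in X$ such that $|f(\bm y)-f(\bm y')|\le\eta$ for all $f\in\cF_i$.

Fix $O_i$ and $(h_j)_{j\in S^+}$. Let $\cG$ consist of all $f_{H,O_i}\in\cF_i$ for which $H$ has these terms. The operators $M(\bm y)$ of Lemma \ref{l:eig} are the same for all members of $\cG$, and they act on a space of dimension $N=d^{|S^+|}$. The number $k$ in Lemma \ref{l:count} is thus at most $C(s/\gamma)^D$. The hypothesis of that lemma holds if $C(s/\gamma)^{2D+1}\E^{-s}\le\eta$, which is true for large $C_2$. We conclude that $\cG$ is a union of at most $\exp(C\ell^{2D}s)$ sets of diameter at most $2\eta$ on $X$, and hence at most $4\eta$ on $\cU$.

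\medskip\noindent\textit{Step 2: Discretizing the local data.}
We use Step 1 with $\gamma/2$ in place of $\gamma$. Let $S^+$ be the corresponding ball, so that $|S^+|\le C\ell^D$, and set $\eta'=\gamma\eta/(4|S^+|)$. The real $1$-Lipschitz functions on $[-1,1]^q$ that are bounded by one have $\eta'$-entropy $O((\eta')^{-q})$ \cite{KT}. Applying this to matrix entries, we see that the maps $h_j$ allowed by Assumption \ref{a:main}(a) have an $\eta'$-net of size $\exp(C(\eta')^{-q})$. The affine ones have an $\eta'$-net of size $\exp(C\log(1/\eta'))$. The observables $O_i$ have an $\eta$-net of size $\exp(C\log(1/\eta))$.

Given $H$ and $O_i$, replace $O_i$ and all $h_j$ with $j\in S^+$ by nearest net elements, to get $\widetilde H$ and $\widetilde O_i$. Then $\nm{\widetilde H(\bm y)-H(\bm y)}\le\gamma\eta/4$ for all $\bm y$. By Weyl's inequality, the gap is at least $\gamma/2$ on the segment from $H(\bm y)$ to $\widetilde H(\bm y)$. By \eqref{e:kato}, the ground state moves by at most $\eta/2$ along this segment. Hence $\nm{f_{H,O_i}-f_{\widetilde H,\widetilde O_i}}_\infty\le2\eta$.

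Apply Step 1 to each choice of net elements. This writes $\cF_i$ as a union of sets of diameter at most $8\eta$, and the logarithm of their number is at most
\[
C|S^+|(\eta')^{-q}+C\log(1/\eta)+C\ell^{2D}s\le C\ell^{D(q+1)}(\gamma\eta)^{-q}.
\]
Here we used $q\ge1$ and $s\le C/(\gamma\eta)$. In the affine case, the first term is replaced by $C|S^+|\log(1/\eta')\le C\ell^Ds$, and the total is at most $C\ell^{2D+1}$. Finally, replace $\eta$ by $\eta/8$ and pick one function from each set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dict}]
Let $\cN_{i,0}=\{0\}$. For $l\in[J]$, let $\cN_{i,l}$ be the $2^{-l}$-net of $\cF_i$ given by Theorem \ref{t:entropy}(a). Let $\Lambda_l$ be the set of triples $\nu=(i,g,g')$ with $g\in\cN_{i,l}$, $g'\in\cN_{i,l-1}$ and $\nm{g-g'}_\infty\le3\cdot2^{-l}$. Let $\Lambda$ be the disjoint union of the $\Lambda_l$, and set
\[
\Psi_\nu=2^l(g-g')/3,\qquad u_\nu^2=L+l+\log|\Lambda_l|,\qquad\nu\in\Lambda_l.
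\]
Then \eqref{e:weights} holds. By \eqref{e:entropy} and $L\ge\log n$, we also have
\[
u_\nu\le C\sqrt L+C(l/\gamma)^{\kappa-1}2^{ql/2},\qquad\nu\in\Lambda_l.
\]
Any $f\in\cF$ has the form $\sum_i\alpha_if_i$ with $f_i\in\cF_i$, $\alpha_i\ge0$ and $\sum_i\alpha_i\le1$. Choose $f_{i,l}\in\cN_{i,l}$ with $\nm{f_i-f_{i,l}}_\infty\le2^{-l}$ for $0\le l\le J$. Then
\[
\sum_i\alpha_if_{i,J}=\sum_{l=1}^J\sum_i\alpha_i(f_{i,l}-f_{i,l-1})
\]
is within $2^{-J}$ of $f$. It equals $g_{\bm c}$ for a vector $\bm c$ with $\sum_{\nu\in\Lambda_l}|c_\nu|\le3\cdot2^{-l}$. Multiplying by the bound on $u_\nu$ and summing over $l$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:prob}}\label{S:prob}

\subsection{Reconstruction map}

Take the dictionary of Theorem \ref{t:dict} with $L=\log(\E n/\delta)$ and $J=\lceil\bar q^{-1}\log_2m\rceil$. Set
\[
\bm A=\big(\Psi_\nu(\bm y_k)/\sqrt m\big)_{k\in[m],\,\nu\in\Lambda},\qquad\lambda=\log(m/L)/\sqrt m.
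\]
Given the vector of labels $\bm f\in\bbR^m$, we define $\hat f=g_{\hat{\bm c}}$, where $\hat{\bm c}$ is the minimizer of
\begin{equation}\label{e:lasso}
\lambda\nm{\bm z}_{1,\bm u}+\nm{\bm A\bm z-m^{-1/2}\bm f}_2,\qquad\bm z\in\bbR^\Lambda,
\end{equation}
of least Euclidean norm. This is the weighted square-root LASSO used in \cite{ADM}. There the weights are uniform norms of polynomials, whereas here $u_\nu^2$ measures the number of bits needed to specify $\Psi_\nu$. The weights are needed for the sharp exponent. With a single net and equal weights, the argument below gives only $m^{-1/(2+q)}$.

\subsection{A uniform sampling inequality}

Our dictionary is not orthonormal, so the weighted restricted isometry property \cite{RW} used in \cite{ADM} does not apply. The following one-sided inequality is enough. Its proof combines a weighted form of Maurey's empirical method with a decomposition into level sets, in the spirit of \cite{Bourgain,HR}.

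\begin{lemma}\label{l:sampling}
Let $L\ge1$, $m\ge3L$ and $\lambda=\log(m/L)/\sqrt m$, and suppose that \eqref{e:weights} holds. Then, with probability at least $1-\E^{-L}$,
\[
\nm{g_{\bm z}}_{L^2_\varrho}\le C\big(\nm{g_{\bm z}}_{\disc}+\lambda\nm{\bm z}_{1,\bm u}\big)\qquad\text{for all }\bm z\in\bbR^\Lambda,
\]
where $C$ is a universal constant.
\end{lemma}

\begin{proof}
Let $K=m/L$ and let $\varrho_m$ be the empirical measure of the sample points. For $1\le a\le a_*=\lceil\log_2K\rceil$, set $t_a=2^{-a}L^{-1/2}$ and $\vartheta_a=t_a^2/(3\log(8K))$.

\medskip\noindent\textit{Step 1: The event.}
Let $\cG_a$ be the set of functions $\vartheta_a\sum_\nu u_\nu N_\nu\Psi_\nu$, where the $N_\nu$ are integers with $\sum_\nu u_\nu^2|N_\nu|\le4/\vartheta_a$. By \eqref{e:weights},
\[
|\cG_a|\le\E^{4/\vartheta_a}\prod_\nu\sum_{N\in\bbZ}\E^{-u_\nu^2|N|}\le\E^{4/\vartheta_a}\prod_\nu\big(1+4\E^{-u_\nu^2}\big)\le\E^{4/\vartheta_a+4}.
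\]
For a fixed measurable set $Z$, we have $\bbE\,\E^{-m\varrho_m(Z)}\le\E^{-m\varrho(Z)/2}$. Hence $\varrho(Z)\le2\varrho_m(Z)+2x/m$ with probability at least $1-\E^{-x}$. Take $x=x_a=4/\vartheta_a+4+a+L$. By the union bound, with probability at least $1-\E^{-L}$,
\begin{equation}\label{e:event}
\varrho(|\tilde g|>3t_a)\le2\varrho_m(|\tilde g|>3t_a)+2x_a/m\qquad\text{for all }a\in[a_*],\ \tilde g\in\cG_a.
\end{equation}
We fix sample points for which this holds.

\medskip\noindent\textit{Step 2: Rounding.}
By homogeneity, it suffices to consider $g=g_{\bm z}$ with $\nm{\bm z}_{1,\bm u}=1$. Fix $a$ and write $t=t_a$ and $\vartheta=\vartheta_a$. The indices with $u_\nu>1/t$ contribute at most $t$ to $\nm g_\infty$, and we set $N_\nu=0$ for them. For the other indices, let $N_\nu$ be independent random roundings of $z_\nu/(\vartheta u_\nu)$ to an adjacent integer, each with mean $z_\nu/(\vartheta u_\nu)$. Both $\bbE|N_\nu|$ and $\operatorname{Var}(N_\nu)$ are at most $|z_\nu|/(\vartheta u_\nu)$. In particular, $\bbE\sum_\nu u_\nu^2|N_\nu|\le1/\vartheta$.

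Let $\tilde g=\vartheta\sum_\nu u_\nu N_\nu\Psi_\nu$. For fixed $\bm y$, the variable $\tilde g(\bm y)-\bbE\tilde g(\bm y)$ is a sum of independent centred terms, each bounded by $\vartheta/t$, with total variance at most $\vartheta$. By Bernstein's inequality, the probability that $|\tilde g(\bm y)-g(\bm y)|>2t$ is at most
\[
2\exp\big(-3t^2/(8\vartheta)\big)\le1/(4K).
\]
Three applications of Markov's inequality, each with failure probability at most $1/4$, now give a realization $\tilde g\in\cG_a$ for which $\{|\tilde g-g|>2t\}$ has measure at most $1/K=L/m$ under both $\varrho$ and $\varrho_m$. With \eqref{e:event}, this yields
\begin{equation}\label{e:level}
\varrho(|g|>5t_a)\le2\varrho_m(|g|>t_a)+(2x_a+3L)/m.
\end{equation}

\medskip\noindent\textit{Step 3: Summing over the levels.}
Since $\nm g_\infty\le L^{-1/2}$, we have the pointwise bounds
\[
g^2\le25t_{a_*}^2+100\sum_{a=1}^{a_*}t_a^2\mathbf 1_{\{|g|>5t_a\}},\qquad\sum_{a=1}^{a_*}t_a^2\mathbf 1_{\{|g|>t_a\}}\le\tfrac43g^2.
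\]
Also $t_{a_*}^2\le1/m$ and $\sum_at_a^2(2x_a+3L)\le C\log^2K$. Integrating the first bound and using \eqref{e:level}, we obtain $\nm g_{L^2_\varrho}^2\le C(\nm g_{\disc}^2+\lambda^2)$.
\end{proof}

\subsection{Final arguments}

\begin{proof}[Proof of Theorem \ref{t:prob}]
The event of Lemma \ref{l:sampling} has probability at least $1-\delta$ and does not involve $f$ or $\bm e$. Suppose that it occurs. Given $f$, let $\bm c$ be as in Theorem \ref{t:dict}. The value of \eqref{e:lasso} at $\bm c$, and hence also at $\hat{\bm c}$, is at most
\[
\xi=\lambda\nm{\bm c}_{1,\bm u}+2^{-J}+\nm{\bm e}_2/\sqrt m.
\]
By the triangle inequality, $\nm{\bm A(\hat{\bm c}-\bm c)}_2+\lambda\nm{\hat{\bm c}-\bm c}_{1,\bm u}\le2\xi$. Since $\nm{\bm A\bm z}_2=\nm{g_{\bm z}}_{\disc}$, Lemma \ref{l:sampling} gives
\[
\nm{f-\hat f}_{L^2_\varrho}\le2^{-J}+\nm{g_{\hat{\bm c}-\bm c}}_{L^2_\varrho}\le C\xi.
\]
Now \eqref{e:main} follows from the bound on $\nm{\bm c}_{1,\bm u}$ and $m^{1/\bar q}\le2^J\le2m^{1/\bar q}$.

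For the last assertion, note that a function $(\log x)^ax^{-1/\bar q}$ is nonincreasing on $[3,\infty)$ up to a constant factor. So the first term in \eqref{e:main} is at most $C\gamma^{-\kappa}(\log K)^{\kappa+1}K^{-1/\bar q}$ for any $3\le K\le m/L$. Let $W=\gamma^{-1}\log(1/\varepsilon)$. Under \eqref{e:m} we may take $K=\varepsilon^{-\bar q}W^{\bar q(2\kappa+1)}$. Then $\log K\le CW$, and the bound is at most $C\varepsilon$.
\end{proof}

\section{Proofs of Theorems \ref{t:minimax} and \ref{t:single}}\label{S:exp}

\begin{proof}[Proof of Theorem \ref{t:minimax}]
\textit{Step 1: Upper bound.}
Let $\delta=1/m$, so that $L\le C\log(n)\log(m)$. If $R_m=1$ or $m<3L$, then the zero map suffices. Otherwise, use the map of Theorem \ref{t:prob} and clip its output to $[-1,1]$. Clipping does not increase the error, and the exceptional event contributes at most $4/m$ to the mean squared error. The bound now follows from \eqref{e:main}.

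\medskip\noindent\textit{Step 2: Lower bound.}
Let $\phi:[-1,1]^q\to[-1,1]$ be $C^1$ and $1$-Lipschitz. Let $-h_j(y)$ be the projection onto $(\cos(\phi(y)/2),\sin(\phi(y)/2),0,\dots,0)$ at site $j$, and let $-h_k$ be a fixed rank-one projection at site $k$ for $k\ne j$. The gap is one. Taking for $O$ the Pauli matrix $X$ in the first two coordinates of site $j$, we see that $\bm y\mapsto\sin\phi(y_j)$ belongs to $\cF$. We apply two standard arguments to these functions.

First, let $\varrho$ be uniform and divide $[-1,1]^q$ into $K^q$ equal cubes, where $K=\lceil(2m)^{1/q}\rceil$. Let $\phi$ be a sum of rescaled copies of one smooth bump, of height $c/K$, one in each cube and with independent random signs. At least half of the cubes contain the $j$th component of no sample point, and the signs of these cubes are independent of the data. The mean squared error of any map, averaged over the signs, is therefore at least $cK^{-2}$. Hence $\theta_m\ge cm^{-1/q}$.

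Second, let $k=\lfloor\log_2n\rfloor$ and assign distinct sites $j(\bm\sigma)$ to the vectors $\bm\sigma\in\{\pm1\}^k$. Let $f_{\bm\sigma}(\bm y)$ be the sine of the first coordinate of $y_{j(\bm\sigma)}$. For $a\in[k]$, let $\bm y^{(a)}$ be a point at which this coordinate equals $\sigma_a$, for every $\bm\sigma$. Let $\varrho$ give mass $p=\min\{1/k,1/(2m)\}$ to each $\bm y^{(a)}$, and the remaining mass to $\bm0$. Each $\bm y^{(a)}$ is missed by the sample with probability at least $1/2$. In that case, for uniformly random $\bm\sigma$, the value $f_{\bm\sigma}(\bm y^{(a)})=\sigma_a\sin1$ is independent of the data. Hence $\theta_m^2\ge\frac12kp\sin^21\ge c\min\{1,\log(n)/m\}$. The two bounds together give $\theta_m\ge cR_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:single}]
We estimate each term of $O=\sum_iO_i$ separately and add the results. By Minkowski's inequality, it suffices to treat $O=O_i$ with $\nm{O_i}=1$. Let $f=f_{H,O_i}$. By informational completeness, $O_i$ is a real linear combination of the product measurement operators on $B(i,r_0)$, with coefficients bounded by $C$. The coefficient of the observed outcome is a random label $F$ with $|F|\le C$ and $\bbE(F\mid\bm y)=f(\bm y)$.

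Let $\cN$ be the $\eta$-net of Theorem \ref{t:entropy}, and let $\hat f\in\cN$ minimize the empirical squared loss. The analysis of this estimator is standard. For $g\in\cN$, the variable $Z_g=(g(\bm y)-F)^2-(f(\bm y)-F)^2$ satisfies
\[
\bbE Z_g=\nm{g-f}^2_{L^2_\varrho},\qquad|Z_g|\le C,\qquad\bbE Z_g^2\le C\,\bbE Z_g.
\]
So $\bbE\,\E^{-cZ_g}\le\E^{-c\,\bbE Z_g/2}$ for a small constant $c$. Let $\bar Z_g$ be the average of $Z_g$ over the $m$ samples. By independence and Jensen's inequality,
\[
\bbE\max_{g\in\cN}\big(\tfrac12\nm{g-f}^2_{L^2_\varrho}-\bar Z_g\big)\le\frac{\log|\cN|}{cm}.
\]
Since $\bbE\bar Z_{\hat f}\le\min_g\bbE Z_g\le\eta^2$, we obtain $\bbE\nm{\hat f-f}_{L^2_\varrho}^2\le2\eta^2+C\log|\cN|/m$. Now use \eqref{e:entropy} with $\eta=\frac12m^{-1/(2+q)}$, or with $\eta=\frac12m^{-1/2}$ in the affine case.
\end{proof}

\section{Proofs of Theorem \ref{t:hard} and Corollary \ref{c:hard}}\label{S:hard}

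The ground state below is a superposition of fronts that sweep the square and pick up a phase at each site. Such fronts serve as clocks in space-time circuit-to-Hamiltonian constructions \cite{Janzing,BT,GTV}, where the gap closes as the system grows. We keep the gap open by charging a constant energy for the presence of a front, regardless of its length. The point is that the front still crosses all $r^2$ sites with amplitude $\exp(-O(r^{3/2}))$.

A set $Y\subseteq\Omega=[r]^2$ is \emph{lower} if $v\in Y$, $v'\in\Omega$ and $v'\le v$ componentwise imply $v'\in Y$. We write $Y'\sim Y$ if two lower sets differ by one site, and $\Delta\varphi(Y)=\sum_{Y'\sim Y}(\varphi(Y')-\varphi(Y))$.

\begin{proof}[Proof of Theorem \ref{t:hard}]
\textit{Step 1: The Hamiltonian.}
A site has ten basis states. It is either \emph{blank}, or it is \emph{occupied} and has an east and a north register, each with a value in $\{0,1,-1\}$. For $v=(v_1,v_2)$ and $a=\pm1$, define an occupied state $\sigma_v(a)$ as follows. Its east register is $a$ if $v_1<r$ or $v=(r,r)$, and $0$ otherwise. Its north register is $a$ if $v_2<r$, and $0$ otherwise. At least one register of $\sigma_v(a)$ equals $a$.

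Consider the configurations in which $v$ is blank, its west neighbour is occupied with east register $a$, and its south neighbour is occupied with north register $a$. Conditions on neighbours outside $\Omega$ are dropped. On such a configuration, let $T_{v,a}$ reset those registers to $0$ and put $v$ in the state $\sigma_v(a)$. Let it annihilate all other configurations. Then $T_{v,a}$ is a partial isometry whose initial and final spaces are orthogonal.

Let $V_v$ be the projection onto the configurations in which $v$ is occupied and has no occupied west or south neighbour. With $\alpha_v=\pi s_vy_v/2$, define
\[
8h_v(y_v)=4V_v+\sum_{a=\pm1}\Big(T_{v,a}^*T_{v,a}+T_{v,a}T_{v,a}^*-\E^{\I a\alpha_v}T_{v,a}-\E^{-\I a\alpha_v}T_{v,a}^*\Big).
\]
Each bracket is positive semidefinite, has norm at most $2$, and has a $y_v$-derivative of norm at most $\pi/2$. So Assumption \ref{a:main}(a) holds.

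\medskip\noindent\textit{Step 2: The gap.}
Let $|o\rangle$ be the blank configuration. In any other configuration, $V_v=1$ for an occupied site $v$ with minimal $v_1+v_2$. Hence
\begin{equation}\label{e:gap}
8H(\bm y)\ge4\big(I-|o\rangle\langle o|\big).
\end{equation}
By the min-max principle, the second eigenvalue of $8H(\bm y)$ is at least $4$. Only the two moves at $v=(1,1)$ act on $|o\rangle$, so the lowest eigenvalue satisfies $0\le E\le\langle o|8H(\bm y)|o\rangle=2$. Thus Assumption \ref{a:main}(b) holds with $\gamma=1/4$.

\medskip\noindent\textit{Step 3: The ground state.}
For a lower set $Y$ and $a=\pm1$, define a configuration $|Y,a\rangle$ as follows. The sites outside $Y$ are blank. A site $v\in Y$ is in the state $\sigma_v(a)$, except that each register pointing to another site of $Y$ is $0$. In particular, $|\emptyset,a\rangle=|o\rangle$.

Let $Y\ne\emptyset$. By the definitions, $T_{v,b}|Y,a\rangle=|Y\cup\{v\},a\rangle$ if $b=a$, $v\notin Y$ and $Y\cup\{v\}$ is lower, and it is zero otherwise. Likewise, $T_{v,b}^*|Y,a\rangle=|Y\setminus\{v\},a\rangle$ if $b=a$, $v\in Y$ and $Y\setminus\{v\}$ is lower, and it is zero otherwise. Also $\sum_vV_v|Y,a\rangle=|Y,a\rangle$, since only $v=(1,1)$ contributes.

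The span of these configurations is therefore invariant under $H(\bm y)$. It contains $|o\rangle$, so by Step 2 it contains the ground state. Let $\alpha(Y)=\sum_{v\in Y}\alpha_v$. In the basis $\E^{\I a\alpha(Y)}|Y,a\rangle$, the operator $8H(\bm y)$ is a graph Laplacian plus the potential $4\cdot\mathbf 1_{\{Y\ne\emptyset\}}$. The graph consists of two copies of the graph of lower sets, joined at $\emptyset$. This matrix does not depend on $\bm y$ or $\bm s$. By the Perron--Frobenius theorem, its ground state is positive, and it is symmetric in the two copies. Hence
\[
\psi(\bm y)=\varphi(\emptyset)|o\rangle+\sum_{Y\ne\emptyset}\sum_{a=\pm1}\varphi(Y)\E^{\I a\alpha(Y)}|Y,a\rangle,
\]
where $\varphi>0$ depends on $r$ only. For $Y\ne\emptyset$, the eigenvalue equation gives $\Delta\varphi(Y)=(4-E)\varphi(Y)\le4\varphi(Y)$. Moreover, \eqref{e:gap} and $E\le2$ give $\varphi(\emptyset)^2\ge1/2$. Lemma \ref{l:amp} now shows that $\varphi(\Omega)\ge\exp(-Cr^{3/2})$.

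\medskip\noindent\textit{Step 4: The observable.}
Let $O$ act on the site $v=(r,r)$ by exchanging $\sigma_v(1)$ and $\sigma_v(-1)$ and annihilating the other basis states. This site is occupied only when $Y=\Omega$, and the configurations $|\Omega,\pm1\rangle$ agree at all other sites. Therefore
\[
\langle\psi(\bm y),O\psi(\bm y)\rangle=2\varphi(\Omega)^2\cos(2\alpha(\Omega))=2\varphi(\Omega)^2\cos\Big(\pi\sum_vs_vy_v\Big).
\]
For large $C_0$ we have $\tau\le2\varphi(\Omega)^2$, and it remains to multiply $O$ by $\tau/(2\varphi(\Omega)^2)$.
\end{proof}

\begin{remark}
The construction also works for qubits, with $r_0=2$. Encode each site in a $2\times2$ block of qubits, and treat the six spare states as occupied states that take part in no move.
\end{remark}

\begin{proof}[Proof of Corollary \ref{c:hard}]
(a) Let $r$ be the largest integer for which $\tau>2\varepsilon$. Then $n=r^2$ is of order $\log^{4/3}(1/\varepsilon)$. The $2^n$ functions $f_{\bm s}$ are orthogonal in $L^2_\varrho$, with squared norms at least $\tau^2/2$. Let $V$ be a space of dimension $N\le2^{n-1}$. By Bessel's inequality, the squared norms of the projections of the normalized functions onto $V$ sum to at most $N$. So the average over $\bm s$ of $\operatorname{dist}(f_{\bm s},V)^2$ is at least $\tau^2/4>\varepsilon^2$. The space in the statement does not depend on $\bm s$, and this inequality survives taking expectations over the sample points. Hence $N>2^{n-1}$.

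(b) After padding, we may assume that $n=r^2$. Let $\varrho$ be uniform on $\{0,1\}^\Omega$, where $f_{\bm s}(\bm y)=\tau(-1)^{\bm s\cdot\bm y}$. Turn each noisy parity bit $b$ into the label $\tau(-1)^b$. Then $\bbE\nm{\bm e}_2^2=4\tau^2\beta m$, so $\nm{\bm e}_2^2\le40\tau^2\beta m$ with probability at least $9/10$. Choose $\beta$ with $C_*\sqrt{40\beta}\le1/8$, and run the algorithm with $\varepsilon=\tau/8$. With probability at least $4/5$, we get $\nm{f_{\bm s}-\hat f}_{L^2_\varrho}\le\tau/4$. The sign of $\hat f$ then agrees with $(-1)^{\bm s\cdot\bm y}$ on at least $15/16$ of the points. Comparing its signs at a random point and at the same point with bit $v$ flipped reveals $s_v$ with probability at least $7/8$. Majority votes recover $\bm s$, and the total time is $\mathrm{poly}(n,1/\tau)=2^{O(n^{3/4})}$.
\end{proof}

\appendix

\section{A supporting result on lower sets}

The proof below uses a maximum principle. Exponential weights like the function $\Phi$ are familiar from the analysis of biased growth processes \cite{GPR}.

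\begin{lemma}\label{l:amp}
Let $r\ge2$ and let $\varphi$ be a positive function on the lower subsets of $\Omega=[r]^2$, with $\Delta\varphi(Y)\le4\varphi(Y)$ for all $Y\ne\emptyset$. Then $\varphi(\Omega)\ge\exp(-Cr^{3/2})\varphi(\emptyset)$ for a universal constant $C$.
\end{lemma}

\begin{proof}
\textit{Step 1: A crude bound.}
A lower set has at most $2r$ neighbours. So the hypothesis gives $\varphi(Y')\le(2r+4)\varphi(Y)$ whenever $Y'\sim Y\ne\emptyset$. Removing one site at a time, we get
\begin{equation}\label{e:crude}
\varphi(Y)\ge(2r+4)^{-|Y|}\varphi(\emptyset).
\end{equation}

\medskip\noindent\textit{Step 2: An identity for the corners.}
Let $\cR$ be the set of sites that can be removed from $Y$, and $\cA'$ the set of sites of $\bbN^2$ that can be added to it, so that the result is lower in $\bbN^2$. Let $\cA=\cA'\cap\Omega$. Checking the possible $2\times2$ patterns shows that, on $\bbZ^2$,
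\[
\mathbf 1_Y-\mathbf 1_{Y+(1,0)}-\mathbf 1_{Y+(0,1)}+\mathbf 1_{Y+(1,1)}=\mathbf 1_{\{(1,1)\}}-\mathbf 1_{\cA'}+\mathbf 1_{\cR+(1,1)}.
\]
Summing over $\bbZ^2$ gives $|\cA|\le|\cA'|=|\cR|+1$. Next, let $\rho=1+r^{-1/2}\le2$, $\omega(v)=\rho^{v_1+v_2}$ and $\Phi(Y)=\sum_{v\in Y}\omega(v)$. Summing against $\omega$ gives
\[
(\rho-1)^2\Phi(Y)=\rho^2-\sum_{v\in\cA'}\omega(v)+\rho^2\sum_{v\in\cR}\omega(v).
\]
Therefore
\begin{equation}\label{e:drift}
\rho\sum_{v\in\cR}\omega(v)-\rho^{-1}\sum_{v\in\cA}\omega(v)\ge\frac{\Phi(Y)}{r\rho}-\rho\ge\frac{\Phi(Y)}{2r}-2.
\end{equation}

\medskip\noindent\textit{Step 3: Comparison.}
Let $p=48r$ and $\chi(Y)=\rho^{-|Y|}(1+\Phi(Y))^{-p}\le1$. Since $(1+x)^{-p}\ge1-px$ for $x>-1$,
\[
\frac{\Delta\chi(Y)}{\chi(Y)}\ge|\cA|(\rho^{-1}-1)+|\cR|(\rho-1)+\frac{p}{1+\Phi(Y)}\Big(\rho\sum_{v\in\cR}\omega(v)-\rho^{-1}\sum_{v\in\cA}\omega(v)\Big).
\]
The first two terms sum to at least $-1$, because $|\cA|\le|\cR|+1$ and $\rho+\rho^{-1}\ge2$. If $\Phi(Y)\ge8r$, then \eqref{e:drift} shows that the last term is at least $p/(8r)=6$. Thus $\Delta\chi(Y)\ge5\chi(Y)$ whenever $\Phi(Y)\ge8r$.

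Let $Y_*$ minimize $\varphi/\chi$, with minimum value $\mu>0$. Then $\Delta\varphi(Y_*)\ge\mu\Delta\chi(Y_*)$. If $\Phi(Y_*)\ge8r$, this gives $\Delta\varphi(Y_*)\ge5\varphi(Y_*)$, contrary to the hypothesis. Hence $|Y_*|\le\Phi(Y_*)<8r$, and \eqref{e:crude} gives
\[
\mu\ge\varphi(Y_*)\ge(2r+4)^{-8r}\varphi(\emptyset).
\]
Finally, $\varphi(\Omega)\ge\mu\chi(\Omega)$ and
\[
-\log\chi(\Omega)\le r^2\log\rho+48r\log(1+r^2\rho^{2r})\le Cr^{3/2}.\qedhere
\]
\end{proof}

\end{document}
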